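# Deformed $W_3$ currents and local quantum fields for factorized scattering with a bound state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct local quantum field theories whose factorized S-matrices have a bound state pole. They are the three-state Potts field theory, and the $A_2^{(1)}$ affine Toda and Bullough–Dodd theories at every real coupling other than the self-dual one. The form factors are the correlation functions of deformed $W_3$ currents. We prove that the expansions of all multipoint functions converge, that the fields commute at spacelike separation, and that the theories are asymptotically complete with the prescribed S-matrix. The Potts fields satisfy all Wightman axioms. In the other two models the fields are strictly localizable in the sense of Jaffe.

## 1 Introduction

Deformed Virasoro and $W$ algebras [2] appear in two kinds of solvable models. On the lattice they govern the Andrews–Baxter–Forrester (ABF) models [3]. Hou and Yang [1] placed their screening currents in a dynamical elliptic algebra, took its scaling limit as a symmetry of massive field theory, and proposed an extension to deformed $W_n$ algebras. In the continuum, Lukyanov [4] and Brazhnikov and Lukyanov [5] found that the deformed currents create the particles. Their correlation functions solve the form factor equations [6].

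The purpose of this algebra is to produce quantum field theories. For that one must sum the form factors over intermediate states and prove that the resulting fields are local. Convergence of the sum is a long-standing problem [7]. For diagonal S-matrices without poles in the physical strip, Lechner and Alazzawi [8] obtained local observables in sufficiently large regions by an abstract argument. Bostelmann and Cadamuro [9] constructed pointlike fields in the Ising model. Kozlowski [10] proved convergence of the sinh-Gordon two-point functions, and Kozlowski and Simon [11] derived the Wightman axioms for that model assuming convergence of the multipoint series.

None of these results allows bound states. For the Bullough–Dodd, $Z_N$ and affine Toda S-matrices, Cadamuro and Tanimoto [12] found weakly commuting fields localized in infinite wedges. To our knowledge, no local quantum field theory has been constructed for any factorized S-matrix with a bound state pole.

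We construct such theories for three S-matrices:

- model P, the three-state Potts field theory [13], which is the expected scaling limit of the four-height ABF model on the $Z_3$ critical line (compare [15]);
- model T, the $A_2^{(1)}$ affine Toda theory [14];
- model B, the Bullough–Dodd theory [14].

Let $\mathcal J$ be the space of functions $f$ on $\mathbb R^2$ such that $e^{\tau\log^4(2+|K|)}\partial^\alpha\hat f(K)$ is bounded for all $\tau$ and $\alpha$. It is of Jaffe type [19] and contains all compactly supported Gevrey functions.

**Theorem.** *In each model, formula (13) defines operator-valued distributions $O_h$, indexed by the admissible functions $h$ of section 3.2, on a common dense invariant domain containing the vacuum. The test functions are the Schwartz functions in model P, and those of $\mathcal J$ in models T and B.*

1. *The form factor expansions of all smeared multipoint functions converge absolutely.*
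2. *The fields are Poincaré covariant, the family is closed under adjoints, and any two fields commute at spacelike separation.*
3. *The energy is positive with a mass gap, and the vacuum is unique and cyclic.*
4. *The Haag–Ruelle scattering states are complete, and the scattering operator is the factorized one with two-particle amplitudes (3).*

The form factors are known in substance [4,5,16], and the insertions that give descendant fields follow [17]. Proving locality by shifting contours is Smirnov's idea [6]; for its formal extension to bound states see [6,7]. Definite Fourier transforms of pair potentials are also used in [10]. The new ingredients are a positivity property which covers incoming and outgoing particles together, and the operator bounds that follow from it. They make the cancellation of bound state residues an identity between operators.

Section 2 describes the S-matrices and the space of states, and section 3 the form factors. The fields are constructed in section 4. Sections 5 and 6 prove locality and compute the scattering states. Section 7 discusses what remains open. The estimates are proved in the appendix. The letters $c,C$ denote positive constants which may change from line to line.

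## 2 The scattering theories

### 2.1 The S-matrices

Set $\varpi=\pi/3$ and $s_k=2\sinh\frac12(z+ik\varpi)$. A *particle* is a pair $p=(a,z)$ with charge $a=\pm1$ and rapidity $z\in\mathbb C$. In model B the label $a$ is dropped. Put
$$p^k=((-1)^ka,\ z+ik\varpi).$$
Thus $p^3$ is the crossed particle, and $p$ is the bound state of $p^{-1}$ and $p^1$.

Configurations are written as formal sums of particles, and $Z^k$ is defined termwise. The charge $q(Z)$ and the momentum $K(Z)=\sum(\cosh z,\sinh z)$ are additive. Note that $K(p^{-1}+p^1)=K(p)$.

Fix a coupling $0<b<1$ and define
$$\Phi^P_+=\frac{1-e^z}{1-e^{z-2i\varpi}},\quad \Phi^P_-=\frac{1-e^{z+i\varpi}}{1+e^z},\quad \Phi^T_\pm=\frac{\Phi^P_\pm(z)}{\Phi^P_\pm(z+i(1-b)\varpi)},\quad \Phi^B=\Phi^T_+\Phi^T_-.\tag{1}$$
Write $\Phi(p,p')=\Phi_{aa'}(z'-z)$. Every function of two particles is extended bimultiplicatively to formal sums. Direct substitution gives
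$$\Phi(p^{-1}+p^1,\cdot)=\Phi(p,\cdot),\qquad \Phi(p^3,\cdot)=\Phi(p,\cdot)^{-1},\tag{2}$$
and the same in the second argument.

As in [18], the S-matrix is $S(p,p')=\Phi(p,p')/\Phi(p',p)$. Explicitly,
$$S^P_+=\frac{s_2}{s_{-2}},\qquad S^T_+=\frac{s_2\,s_{b-1}\,s_{-1-b}}{s_{-2}\,s_{1-b}\,s_{1+b}},\qquad S_-(z)=S_+(i\pi-z),\qquad S^B=S^T_+S^T_-.\tag{3}$$
Weak–strong duality is $b\to-b$, so only the self-dual point $b=0$ is left out.

In the strip $0\le\operatorname{Im}(z'-z)\le\pi$, the function $\Phi(p,p')$ has simple poles at $p'=p^2,p^3$ and a simple zero at $p'=p$. Let $\dot\Phi$ be its derivative at this zero. The only other zeros or poles in the strip are the *auxiliary zeros* $i(1+b)\varpi$ of $\Phi^T_+$ and $i(2+b)\varpi$ of $\Phi^T_-$.

### 2.2 The space of states

On real configurations $\Gamma=p_1+\dots+p_k$, with rapidities $\gamma_r$, define
$$\int d\tilde\nu(\Gamma)=\sum_{k\ge0}\frac1{k!}\sum_{a_1,\dots,a_k}\int\prod_{r\ne s}\Phi(p_r,p_s)\prod_r\frac{i\dot\Phi\,d\gamma_r}{2\pi},\qquad \nu=|\tilde\nu|.\tag{4}$$
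Let $\varsigma=e^{-2\pi i/3}$ in model P and $\varsigma=1$ otherwise. From (1) we have $i\dot\Phi/\varsigma>0$, and for real configurations
$$\overline{\Phi(X,Y)}=\varsigma^{-2q(X)q(Y)}\Phi(Y,X),\qquad d\tilde\nu=\varsigma^{q^2}d\nu.\tag{5}$$

The Hilbert space is $\mathcal H=L^2(\nu)$. The vacuum $\Omega$ is supported on the empty configuration. Translations act by $e^{iK(Z)\cdot x}$, and boosts shift the rapidities. Hence the vacuum is unique, the energy $H$ is positive, and the mass shell $K^2=1$ is isolated.

Put $\Phi_<(Z)=\prod_{r<s}\Phi(p_r,p_s)$. Multiplication by $\Phi_<$ identifies $\mathcal H$ with the usual $S$-symmetric Fock space.

## 3 Form factors from the Miura transformation

### 3.1 The contraction function

Set $t=\varpi\omega$, $y=\cosh t$ and $g_k=\cosh(3-k)t$. An even function $L$ has *symbol* $m$ if, as a distribution,
$$L''(x)=\int_0^\infty\frac{\omega\,m}{\sinh3t}\cos\omega x\,d\omega .$$
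The symbol of $\log|s_k(x)|$ is $g_k$ for $0\le k\le6$.

Let $d=s_1s_{-1}$ in model P, and $d=s_1s_{-1}/(s_bs_{-b})$ otherwise. Then $\log d$ has symbol $D=2g_1$ or $D=2(g_1-g_b)$ respectively. Define
$$\log\xi_-(z)=C_0+\int_0^\infty\frac{D}{4y^2-1}\,\frac{1-\cos\omega z}{\omega\sinh3t}\,d\omega,\qquad \xi_+(z)=\xi_-(z+i\varpi)\,\xi_-(z-i\varpi).$$
In model B put $\xi=\xi_+\xi_-$.

The integral converges for $|\operatorname{Im}z|<\pi$ in model P and for $|\operatorname{Im}z|<(2+b)\varpi$ otherwise. Since $1+2\cosh2t=4y^2-1$, the real constant $C_0$ can be chosen so that
$$\xi_-(z+2i\varpi)\,\xi_-(z)\,\xi_-(z-2i\varpi)=d(z).\tag{6}$$
This continues the even functions $\xi_\pm$ meromorphically.

For $|\operatorname{Im}z|\le\pi$, the function $\xi_+$ has simple zeros at $\pm2i\varpi$, and $\xi_-$ at $\pm i\pi$. Their only poles there are simple poles at the auxiliary zeros of $\Phi_\pm$ and their negatives. As $\operatorname{Re}z\to\pm\infty$, the second derivative of $\log\xi_-$ decays exponentially. By (6), $\log\xi_-$ therefore tends exponentially fast to $\pm z/3$ in model P, and to $0$ otherwise.

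Write $\xi(p,p')=\xi_{aa'}(z'-z)$. Then
$$\xi(p^{-1}+p^1-p,\ p')=\begin{cases}1,&a'=a,\\ d(z'-z),&a'=-a\ \text{ or model B}.\end{cases}\tag{7}$$
Now $p+p^{\pm3}$ is a sum of two combinations of this kind. Applying (7) twice gives
$$\xi(X,p^3)=S(X,p)\,\xi(X,p^{-3}).\tag{8}$$

### 3.2 The form factors

The Miura transformation writes a deformed $W_3$ current as $Y(p)+Y(p^1)Y(p^2)^{-1}+Y(p^3)^{-1}$. Accordingly, set
$$U_0(p)=p,\qquad U_1(p)=p^1-p^2,\qquad U_2(p)=-p^3.$$
Let $d_k=d(z'-z+ik\varpi)$. By (7), $\xi(U_l(p),U_{l'}(p'))=\xi(p,p')f_{ll'}$, where
$$f_{ll'}=\begin{cases}1/d_{\operatorname{sgn}(l'-l)},&a'=a,\ l\ne l',\\ 1/d_{l'-l},&a'=-a,\ l+l'=2,\\ 1,&\text{otherwise}.\end{cases}\tag{9}$$
In model B, $f_{ll'}$ is the product of the values for $a'=a$ and $a'=-a$.

Put $\kappa_0=\kappa_2=\xi(p,p)^{1/2}$ and $\kappa_1=\xi(p,p)/\xi(p,p^1)$. These positive numbers coincide in models P and T. In model B, $\kappa_0^2=d(0)\kappa_1^2$.

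For $U=\sum n_r(a_r,z_r)$ and $k\in\mathbb Z$, let $\pi_{a,k}(U)=\sum_{a_r=a}n_re^{kz_r}$. The *weight* of $U$ is $\operatorname{wt}U=(\pi_{a,0}(U))_a$. A function $h(U)$ is *admissible* if it is a monomial in the $\pi_{a,k}$ times a function of the weight. That function must have finite support in model P, and at most exponential growth otherwise. Define
$$\mathcal P_h(p_1+\dots+p_n)=\sum_{l\in\{0,1,2\}^n}h\Big(\sum_rU_{l_r}(p_r)\Big)\prod_r\kappa_{l_r}\prod_{r<s}\xi\big(U_{l_r}(p_r),U_{l_s}(p_s)\big).\tag{10}$$

This function is symmetric. A common shift of the rapidities by $\lambda$ multiplies it by $e^{s\lambda}$, with an integer spin $s$. The usual form factor is $\Phi_<\mathcal P_h$, and Smirnov's axioms take the following form.

**Proposition 1.** *For $|\operatorname{Im}(z_r-z_s)|\le\pi$, the function $\mathcal P=\mathcal P_h$ is holomorphic, apart from simple poles at auxiliary zeros of the $\Phi(p_r,p_s)$. Moreover*
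$$\mathcal P(Z+p^3)=S(Z,p)\,\mathcal P(Z+p^{-3}),\tag{11a}$$
$$\mathcal P(Z+p^{-1}+p^1)=\mathcal P(Z+p),\tag{11b}$$
$$\mathcal P(Z+p+p^3)=\big(1-S(Z,p)\big)\,\mathcal P(Z).\tag{11c}$$

*Proof.* Single out two particles $p,p'$. All factors of (10) not belonging to this pair alone depend on it only through $U_l(p)+U_{l'}(p')$.

At $p'=p$, the poles of $f_{ll'}$ and $f_{l'l}$ cancel. At $p'=p^1$, the singular terms are $(l,l')=(2,0)$ and $(1,1)$. Both have $U_l+U_{l'}=p^1-p^3$, and $\kappa_0^2f_{20}$ and $\kappa_1^2f_{11}$ have opposite residues. The case $p'=p^{-1}$ is symmetric. The poles at $p'=p^{\pm2},p^{\pm3}$ are cancelled by zeros of $\xi$.

Equation (11a) holds termwise by (8), since $S(U_l(p),\cdot)=S(p,\cdot)$ and $h$ is $2\pi i$-periodic.

For the pair $(p^{-1},p^1)$, only the terms $(1,0),(2,0),(2,1)$ survive. Their sums $U_l+U_{l'}$ are $U_0(p),U_1(p),U_2(p)$. By (7), $\xi/d_{-1}$ tends to $1/\kappa_1$. In model B the term $(2,0)$ has a further factor $1/d(0)$. The three coefficients are therefore $\kappa_0,\kappa_1,\kappa_2$, which proves (11b).

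For the pair $(p,p^3)$, only $(2,0)$ and $(0,2)$ survive, with sums $0$ and $p-p^6$. By (8) their coefficients are $1$ and $S(p,p)=-1$, and $\xi(X,p-p^6)=S(X,p)$. This proves (11c). ∎

## 4 The field operators

### 4.1 The basic estimate

Let $A$ consist of $j$ outgoing particles and $\Gamma$ of $k$ incoming particles. Denote their rapidities by $z_1,\dots,z_n$, with $n=j+k$, and put $x_r=\operatorname{Re}z_r$. By (10), the kernel
$$F_{jk}(A|\Gamma)=\Phi_<(A)\,\Phi_<(\Gamma)\,\frac{\mathcal P(A+\Gamma^3)}{\Phi(A,\Gamma)}$$
is a sum of $3^n$ terms $h\prod_r\kappa_{l_r}\prod_{r<s}\Lambda_{rs}(z_s-z_r)$.

Let $w(x)=1/\cosh(c_0x)$ with $c_0>0$ small. For a signed measure $\mu$, put
$$Q(\mu)=\iint w(x-x')\,d\mu(x)\,d\mu(x'),\qquad \mathcal G(\mu)=\frac1{2\pi}\int\varkappa\,\hat w\,|\hat\mu|^2d\omega .$$
Here $\varkappa=1$ in model P, so that $\mathcal G=Q$, and $\varkappa=1-\cosh bt/\cosh t$ otherwise. For a configuration, $Q$ means $Q$ of its counting measure.

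**Proposition 2.** *Let $0<\delta\le\delta_0$ with $\delta_0$ small, $|\operatorname{Im}z_r|\le\delta^2$ and $|x_r|\le R$, where $R\ge2$. Let $\mu=\sum_{\rm out}\delta_{x_r}-\sum_{\rm in}\delta_{x_r}$. Let $\ell_r$ be the smaller of $\delta$ and the distance from $z_r$ to the rapidities of the other kind. Then each term, of bounded total weight in model P, satisfies*
$$\sum_{r<s}\log|\Lambda_{rs}|\le CR+C\sum_r\log\frac1{\ell_r}+C\delta\,\big(Q(A)+Q(\Gamma)\big)-c\,\mathcal G(\mu),\tag{12}$$
*with constants independent of $n,R,\delta$.*

The proof is in appendix A.

### 4.2 Definition of the fields

For smooth $\Psi$, and $Z$ with distinct real rapidities, set
$$(L[\mathcal P]\Psi)(Z)=\sum_{Z=A+B}\int_-d\tilde\nu(\Gamma)\ \mathcal P(A+\Gamma^3)\,\Psi(\Gamma+B)\,\frac{\Phi(\Gamma,B)}{\Phi(A,\Gamma+B)}.\tag{13}$$
The sum is over subsets $A$ of $Z$. The symbol $\int_\mp$ means that the poles of $1/\Phi(A,\Gamma)$ are taken at $\gamma\mp i0$.

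With $\hat f(K)=\int f(x)e^{iK\cdot x}d^2x$, define
$$O_h(f)=L[(\hat f\circ K)\,\mathcal P_h].$$
The function $(\hat f\circ K)\mathcal P_h$ is the wave function of $O_h(f)\Omega$. For compactly supported $f$ it again satisfies Proposition 1.

The domain $\mathcal D$ is defined as follows, $N$ being the particle number.

- In model P, $\Psi\in\mathcal D$ if for some $\tau>0$ all vectors $(1+H)^ke^{\tau Q}\Psi$ lie in $\mathcal H$.
- In models T and B, $\Psi\in\mathcal D$ if $(N!)^\tau e^{\tau\log^4(2+H)}\Psi\in\mathcal H$ for all $\tau$.

It is dense and Poincaré invariant.

**Proposition 3.** *For $\Psi\in\mathcal D$, the series for $O_h(f)\Psi$ converges absolutely in the norms defining $\mathcal D$ (with a smaller $\tau$ in model P), continuously in the test function $f$. In particular $O_h(f)\mathcal D\subset\mathcal D$.*

The proof is in appendix B. Iteration gives part 1 of the Theorem. Covariance is immediate from (13).

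**Proposition 4.** *(i) $O_h(f)^*\supset O_{h^*}(\bar f)$, where $h^*(U)=\varsigma^{-q(U)^2}\,\overline{h(-\bar U)}$ and the bar on $U$ conjugates the rapidities.*

*(ii) If $\mathcal P$ satisfies Proposition 1, then*
$$(L[\mathcal P]\Psi)(Z)=\sum_{Z=A+B}\int_+d\tilde\nu(\Gamma)\ \mathcal P(A+\Gamma^{-3})\,\Psi(\Gamma+B)\,\frac{\Phi(B,\Gamma)}{\Phi(\Gamma+B,A)}.\tag{14}$$

*Proof.* (i) We have
$$\langle\Psi',L[\mathcal P]\Psi\rangle=\int d\nu(B)\,d\nu(A)\,d\tilde\nu(\Gamma)\ \overline{\Phi(A,B)\Psi'(A+B)}\ \frac{\mathcal P(A+\Gamma^3)}{\Phi(A,\Gamma)}\ \Phi(\Gamma,B)\Psi(\Gamma+B).$$
By (5), the adjoint is $L[\mathcal P^*]$ with $\mathcal P^*(Z)=\varsigma^{-q(Z)^2}\,\overline{\mathcal P(\bar Z^3)}$. The conjugate of $U_l(\bar p^{\,3})$ is $-U_{2-l}(p^{-6})$, and $q(U_l(p))\equiv q(p)\bmod3$. Hence $\mathcal P_h^*=\mathcal P_{h^*}$.

(ii) In each variable of (13), use
$$(\gamma-\theta-i0)^{-1}=(\gamma-\theta+i0)^{-1}+2\pi i\,\delta(\gamma-\theta).$$
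Two variables cannot be fixed at the same particle, because the density (4) vanishes there.

Suppose a variable is fixed at $p\in A$. By (4) and (11c), the result is the term with $p\in B$ multiplied by $-(1-S(A-\Gamma,p))$, where $A,\Gamma$ now denote the remaining particles. Other fixed pairs do not affect this factor, by (2). Adding the original term, each $p\in B$ acquires the factor $S(A-\Gamma,p)$. Finally, (11a) gives
$$\mathcal P(A+\Gamma^3)/\Phi(A,\Gamma)=\mathcal P(A+\Gamma^{-3})/\Phi(\Gamma,A).$$
Together these give (14). ∎

## 5 Local commutativity

**Proposition 5.** *If $f_1$ and $f_2$ have spacelike separated supports, then $O_1=O_{h_1}(f_1)$ and $O_2=O_{h_2}(f_2)$ commute on $\mathcal D$.*

By continuity and a partition of unity, we may take $f_1,f_2$ compactly supported and of Gevrey order 2. We may also assume that $\operatorname{supp}f_2-\operatorname{supp}f_1$ lies in the wedge $x^1>|x^0|$. Put $\mathcal P_i=(\hat f_i\circ K)\mathcal P_{h_i}$.

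### 5.1 Cancellation of the bound state poles

Let $Z$ have distinct real parts and lie in the strip $\lambda<\operatorname{Im}z<\lambda+\pi$. Define
$$G^{12}_\lambda(Z)=\sum_{A,B}\int_{\operatorname{Im}\Gamma=\lambda}d\tilde\nu(\Gamma)\ \mathcal P_1(A+\Gamma^3)\,\mathcal P_2(\Gamma+B)\,\frac{\Phi(\Gamma,B)}{\Phi(A,\Gamma+B)}.\tag{15}$$
In the sum, each particle $p$ of $Z$ is put into $A$ or into $B$. If $p$ lies in the middle third of the strip, there is a third choice: $p^1$ is put into $A$ and $p^{-1}$ into $B$. We denote the three choices by $[p|\,]$, $[\,|p]$ and $[p^1|p^{-1}]$.

The auxiliary poles of $\mathcal P_1,\mathcal P_2$ are cancelled by zeros of $\Phi(A,\Gamma^3)\Phi(\Gamma,B)$. So the integrand is regular on the contour as long as each particle is inside one of the three thirds. On their boundaries we indent the contour.

Appendix C shows that (15) converges absolutely for $-\pi\le\lambda\le0$, locally uniformly up to these boundaries. The same holds for $G^{21}_0$, in which the two fields are interchanged.

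We claim that (15) does not jump when a particle $p$ passes from one third to the next. The real parts are distinct, so particles can be treated one at a time.

*The line $\operatorname{Im}z=\lambda+\varpi$.* Here $u=p^{-1}$ lies on the contour. Only $[p|\,]$ has a pole at $\gamma=u$. By (2),
$$\Phi(p,\gamma)=\Phi(u,\gamma)\Phi(p^1,\gamma)\sim\dot\Phi\,(\gamma-u)\,\Phi(p^1,u).$$
By (11b), the pair $p+u^3$ may be replaced by $p^1$ in $\mathcal P_1$. Using (2) and (4) for the other factors, the integral passing below $u$ minus the one passing above equals $-[p^1|p^{-1}]$. When $p$ rises into the middle third, this cancels the new term.

*The line $\operatorname{Im}z=\lambda+2\varpi$.* Here $u=p^{-2}$ lies on the contour. Only $[\,|p]$ has a pole, and
$$\Phi(\gamma,p)=\frac{\Phi(\gamma,p^{-1})}{\Phi(\gamma,u)}\sim\frac{-1}{\dot\Phi\,(\gamma-u)\,\Phi(p^1,p^{-1})}.$$
Now $u^3=p^1$, and $u+p$ may be replaced by $p^{-1}$ in $\mathcal P_2$. The difference of the two integrals is $+[p^1|p^{-1}]$. When $p$ rises out of the middle third, this replaces the term that is dropped.

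In both cases the factor $\Phi(\gamma,p^{-1})/\Phi(p^1,\gamma)$ of the term $[p^1|p^{-1}]$ is regular at $u$. So there is no second residue, and the claim follows.

By Morera's theorem, $G^{12}_0$ and $G_0^{21}$ are holomorphic in each rapidity throughout the strip. By Cauchy's theorem, applied to a common shift of $\Gamma$, the value $G^{12}_\lambda(Z)$ does not depend on $\lambda$.

### 5.2 Proof of Proposition 5

Let $Z$ be real. By (13), $G^{12}_0(Z)=(O_1O_2\Omega)(Z)$. By (14) and (2), $G^{12}_{-\pi}(Z)=(O_2O_1\Omega)(Z)=G^{21}_0(Z)$. Thus $G^{12}_0=G^{21}_0$ on real configurations. Continuing one variable at a time gives
$$G^{12}_0=G^{21}_0\quad\text{throughout the strip }0\le\operatorname{Im}z\le\pi.\tag{16}$$

Now compose (13) twice on a smooth compactly supported $\Psi$. Suppose that $O_i$ creates the final particles $A_i$ and absorbs the particles $\Delta_i$ of $\Psi$. Let $\Gamma$ be created by $O_2$ and absorbed by $O_1$, and let $B$ be untouched. Relative to $d\tilde\nu(\Gamma)\,d\tilde\nu(\Delta_1)\,d\tilde\nu(\Delta_2)$, the weight of this term is
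$$\Phi(\Gamma,\Delta_1)\Phi(\Delta_1,\Gamma)\,\frac{\Phi(\Gamma+\Delta_1,A_2+B)}{\Phi(A_1,\Gamma+\Delta_1+A_2+B)}\,\frac{\Phi(\Delta_2,\Delta_1+B)}{\Phi(\Gamma+A_2,\Delta_2+\Delta_1+B)}.$$
Put $A=A_1+A_2$, $\Delta=\Delta_1+\Delta_2$ and $X_i=A_i+\Delta_i^3$. By (2), the weight equals
$$\Phi(\Delta_1,\Delta_2)\Phi(\Delta_2,\Delta_1)\,\frac{\Phi(\Delta,B)}{\Phi(A,\Delta+B)}\,\frac{\Phi(\Gamma,X_2)}{\Phi(X_1,\Gamma+X_2)}.$$

The $i0$ prescriptions are all boundary values from the same tube, $\operatorname{Im}\Delta<\operatorname{Im}\Gamma<\operatorname{Im}A$. The integration over $\Gamma$ may therefore be done first [22]. We obtain
$$O_1O_2\Psi=\sum_kL[G^{12}_{0,k}]\Psi,$$
where $G_{0,k}^{12}$ is the part of (15) with $k$ particles in $\Gamma$. The third choice does not occur, because $A+\Delta^3$ lies on the edges of the strip.

By appendix C, the sum over $k$ commutes with the boundary value. Hence $O_1O_2\Psi=L[G_0^{12}]\Psi$, and likewise $O_2O_1\Psi=L[G_0^{21}]\Psi$. These agree by (16).

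So the commutator vanishes on a dense set. Its adjoint is defined on $\mathcal D$, by Proposition 4(i), and it therefore vanishes on $\mathcal D$. ∎

## 6 The scattering states

We use the Haag–Ruelle theorem in Hepp's form, which also holds for Jaffe fields [20]. Let $\hat f_1,\dots,\hat f_n$ be smooth, with compact supports in $\{0<K^2<4,\ K^0>0\}$. Suppose that the ranges of the velocity $v=K^1/\sqrt{1+(K^1)^2}$ on these supports are disjoint intervals. Put
$$\hat f_{r,t}=\hat f_re^{it\varphi},\qquad \varphi=K^0-\sqrt{1+(K^1)^2}.$$
For local fields, $O(f_{1,t})\cdots O(f_{n,t})\Omega$ converges as $t\to\pm\infty$, faster than any power of $t$. The limits $\Psi^{\rm out},\Psi^{\rm in}$ do not depend on the order of the factors.

Taking $h$ to be the indicator of the weight of one particle, we can produce any smooth compactly supported one-particle wave functions $\psi_r=O(f_r)\Omega$ of given charges.

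**Proposition 6.** *If the velocities increase with $r$, then for $\theta_1<\dots<\theta_n$*
$$\Psi^{\rm out}=\frac{\prod_r\psi_r(p_r)}{\prod_{r<s}\Phi(p_r,p_s)},\qquad \Psi^{\rm in}=\frac{\prod_r\psi_r(p_r)}{\prod_{r<s}\Phi(p_s,p_r)},\tag{17}$$
*and the components with other particle numbers vanish.*

*Proof.* We use induction on $n$. Let $\Psi$ be the outgoing state of $\psi_2,\dots,\psi_n$. Let $\chi$ be smooth, with compact support away from coinciding rapidities. Since $\|O(f_{1,t})^*\chi\|$ grows at most polynomially,
$$\langle\chi,\Psi^{\rm out}\rangle=\lim_{t\to+\infty}\langle\chi,O(f_{1,t})\Psi\rangle.$$

In (13), the phase is evaluated at $K(A)-K(\Gamma)$. For every integration variable,
$$\partial\varphi/\partial\gamma=-\cosh\gamma\,(\tanh\gamma-v)<0.$$
So $e^{it\varphi}$ decreases towards the lower half-plane, which is the side from which $\int_-$ is a boundary value. By nonstationary phase [22], all terms with $\Gamma\ne\emptyset$ tend to zero.

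If $\Gamma=\emptyset$, the support of $\hat f_1$ forces $A$ to be one particle $p$. This leaves $\sum\psi_1(p)\Psi(B)/\Phi(p,B)$, which is (17). For $t\to-\infty$, put the fastest particle first and argue in the same way. ∎

Each family in (17) is total in $\mathcal H$. This proves asymptotic completeness and cyclicity of the vacuum. Also $\Psi^{\rm in}=\prod_{r<s}S(p_r,p_s)\,\Psi^{\rm out}$. The Theorem is proved.

## 7 Discussions

The correlation functions of deformed $W_3$ currents define local, asymptotically complete quantum field theories with a bound state. We have not identified these theories with lattice scaling limits or with functional integrals. We have also not proved temperedness in models T and B, where the gain $\mathcal G$ in (12) is weaker because $\varkappa(0)=0$.

The next case is the deformed $W_n$ algebra with $n\ge4$, proposed in [1]. There, single terms of the Miura expansion for the heavier particles have poles at coinciding rapidities. The termwise estimate of Proposition 2 would have to be replaced by one that uses cancellations between terms.

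## Appendix

### A. The proof of Proposition 2

**The pair potentials.** Put $L_{rs}(x)=\log|\Lambda_{rs}(x)|$ for real $x$. Introduce orthonormal vectors $e_{a,0},\dots,e_{a,3}$. Assign a vector $e_r$ to each particle of charge $a$ according to its label $l$:

| | $l=0$ | $l=1$ | $l=2$ |
|---|---|---|---|
| outgoing | $e_{a,0}$ | $e_{a,1}$ | $e_{a,2}$ |
| incoming | $-e_{a,2}$ | $e_{a,3}$ | $-e_{a,0}$ |

Then $L_{rs}$ is bilinear in $e_r,e_s$. This follows from $U_0(p^3)=-U_2(p)$ and $U_2(p^3)=-U_0(p^6)$, together with (2), (8) and $|S|=1$ on the real line. By (9), $\Lambda_{rs}$ has order $\langle e_r,e_s\rangle$ at $0$, and no other real zero or pole.

Consider model P. The matrix of symbols is invariant under charge reversal. It splits into two $4\times4$ blocks, obtained by adding the entry for equal charges to $\epsilon=\pm1$ times the entry for opposite charges.

The symbol of $\log|\xi\Phi|$ is
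$$u=\frac{2g_1}{2y-\epsilon}+(g_0-g_2)+\epsilon(g_1-g_3)=\frac{2yg_0}{2y-\epsilon}.$$
The symbols of $\log|d_k|$ for $k=0,1,2,3$ are $2g_1,\ 2yg_1,\ 2y^2,\ 2y$. So (9) gives
$$m_{00}=m_{22}=u,\qquad m_{11}=m_{33}=u-2\epsilon g_1,\qquad m_{01}=m_{12}=-m_{03}=-m_{23}=u-2yg_1,$$
$$m_{02}=u-2yg_1-2\epsilon y^2=-\frac{2\epsilon y}{2y-\epsilon},\qquad m_{13}=-m_{02}-2y .$$

Use $g_0=4y^3-3y$ and $g_1=2y^2-1$. The vectors $e_0-e_2$ and $e_1+e_3$ are eigenvectors, with eigenvalues
$$2y(2y-\epsilon)(y+\epsilon)\qquad\text{and}\qquad 2(y^2-1)(2y-\epsilon).$$
On the span of $e_0+e_2$ and $e_1-e_3$, the matrix is
$$\frac{2(y-\epsilon)(2y+\epsilon)}{2y-\epsilon}\begin{pmatrix}y(2y+\epsilon)&2\epsilon y\\ 2\epsilon y&2y^2-\epsilon y+1\end{pmatrix}.$$
The matrix in parentheses has determinant $y(y+\epsilon)(2y-\epsilon)^2$.

All eigenvalues are thus positive for $t>0$, and at least $ct^2$ near $t=0$. Hence $M=m/(\omega\sinh3t)$ is bounded below by a positive constant on bounded intervals of $\omega$. At infinity, $\omega M=1+O(e^{-t})$.

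In model T, the symbols of $\log|\xi\Phi|$ and of $\log|d_k|$ for $k=1,2,3$ are the previous ones multiplied by $\varkappa$. The symbol of $\log d_0$ is
$$2(g_1-g_b)=2\varkappa g_1-\frac{2\sinh3t\,\sinh(1-b)t}{y}.$$
The last term contributes to $1/d_0$ the factor
$$\frac{\cosh(3x/2)-\cos(\pi b/2)}{\cosh(3x/2)+\cos(\pi b/2)}\in(0,1),$$
which can be dropped in an upper bound. What remains has matrix $\varkappa M$. Model B corresponds to the block $\epsilon=1$.

**The regular part.** Write $\Lambda_{rs}(z)=\tanh(z/\delta)^{\langle e_r,e_s\rangle}\Lambda^\delta_{rs}(z)$. Replacing $z_r$ by $x_r$ changes $\log|\Lambda^\delta_{rs}|$ by at most $C\delta\,w(x_r-x_s)$. Recall that
$$\log|\tanh(x/\delta)|=-\int_0^\infty\frac{\tanh(\pi\delta\omega/4)}{\omega}\cos\omega x\,d\omega.$$
For $\delta\le\delta_0$ we have
$$M^\delta:=\varkappa M-\frac{\tanh(\pi\delta\omega/4)}\omega\ \ge\ (c\varkappa-C\delta)\,\hat w .\tag{18}$$
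For bounded $\omega$, this follows from $M\ge c$. For large $\omega$, the quantity $1-\tanh(\pi\delta\omega/4)$ is at least $e^{-\pi\delta_0\omega/2}$. It dominates both $|\omega\varkappa M-1|$ and $\omega\hat w$.

Let $L^\delta$ be the smooth potential corresponding to $M^\delta$, and put $\hat e=\sum_re_re^{i\omega x_r}$. In models T and B the potential decays at infinity, so
$$\sum_{r,s}L^\delta_{rs}(x_r-x_s)=-\int_0^\infty\langle\hat e,M^\delta\hat e\rangle\,d\omega .\tag{19}$$
The diagonal terms are $O(\log(1/\delta))$ each. There is a linear functional with value $1$ on the outgoing vectors and $-1$ on the incoming ones, so $|\hat e|\ge c|\hat\mu|$. Thus (18) and (19) give the required bound for the regular part.

In model P, $L^\delta_{rs}(x)-(\operatorname{wt}_r,\operatorname{wt}_s)|x|$ decays at infinity. Here the form has matrix $\frac13\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, and the weight $\operatorname{wt}_r$ is a linear function of $e_r$. So (19) holds when the total weight is zero. In general, add at $R$ and at $-R$ the same bounded vector, carrying minus half the total weight. Since $|R-x|+|R+x|=2R$, this changes the left side of (19) by $O(R+n\log(1/\delta))$. It replaces $\mathcal G(\mu)$ by at least $\frac12\mathcal G(\mu)-C$.

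**The singular part.** We use Onsager's argument [21]. On the cylinder $\mathbb C/i\pi\delta\mathbb Z$, the Laplacian of $\log|\tanh(z/\delta)|$ is $2\pi$ times the difference of the point masses at $0$ and at $i\pi\delta/2$. This kernel is therefore negative semidefinite.

Spread each point $z_r$ over a circle of radius $\ell_r/4$. Terms with $\langle e_r,e_s\rangle=1$ do not decrease, by subharmonicity. Terms with $\langle e_r,e_s\rangle=-1$ are unchanged, because they join an outgoing and an incoming point, whose discs are disjoint. The self-energy of the $r$-th circle is $\log(\ell_r/4\delta)$. Hence
$$\sum_{r<s}\langle e_r,e_s\rangle\log|\tanh((z_s-z_r)/\delta)|\le\tfrac12\sum_r\log(4\delta/\ell_r).$$
Adding the two parts proves (12). ∎

For later use, suppose $j\ge2k$. Then $|\hat\mu(\omega)|\ge j/4$ for $|\omega|\le c/R$. Since $\varkappa\ge c\omega^2$ near zero,
$$\mathcal G(\mu)\ge c\,j^2/R^3\qquad(j\ge2k).\tag{20}$$

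### B. The proof of Proposition 3

**The kernel on unit cubes.** Restrict each rapidity to a unit interval in $[-R,R]$. Let $\rho_r$ be the number of variables whose intervals lie within distance 10 of the $r$-th. Let $Q_{\rm out},Q_{\rm in}$ be the values of $Q$ at the midpoints. Moving the points a bounded distance changes these values by bounded factors.

Fix one term of $F_{jk}$, and distinct outgoing rapidities $\theta_r$. Surround the interval of each incoming variable $\gamma_s$ by a rectangle of half-height $\delta^2$. Choose its vertical sides at distance between 1 and 2 from the interval, and as far as possible from the $\theta_r$. When the incoming variables lie on these rectangles, $\ell_r\ge c\delta^2/\rho_r$ for every $r$.

Apply Cauchy's formula in each $\gamma_s$. The term becomes
$$\sum_\pi T_\pi\prod_{(r,s)\in\pi}\frac1{\gamma_s-\theta_r-i0}.$$
Here $\pi$ runs over the partial pairings in which $\theta_r$ lies inside the $s$-th rectangle. There are at most $\prod_s\rho_s$ of them. The coefficient $T_\pi$ is an integral of an iterated residue over the rectangles of the unpaired variables.

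The point of this decomposition is that $T_\pi$ does not depend on the paired $\gamma_s$. Each summand is therefore a product of Cauchy transforms, of norm $2\pi$, followed by an operator of norm at most $\sup|T_\pi|$.

A residue occurs only if $e_s=-e_r$. For any third particle $i$, the product $\Lambda_{ir}\Lambda_{is}$ then has modulus 1 on the real line. On the rectangles it is regular and bounded by $\exp(C\delta^2w(x_i-x_r))$. What is left is a term of the same kind with the pair removed, and removing the pair does not change $\mu$.

Apply Proposition 2, and note that $|h|\le e^{C(n+R)}$. The operator with kernel $F_{jk}$ between the two cubes has norm at most
$$e^{CR}\prod_r(\rho_r/\delta)^C\ \exp\big(C\delta(Q_{\rm out}+Q_{\rm in})-c\inf\mathcal G(\mu)\big).\tag{21}$$
The infimum is over points within distance 2 of their intervals.

**Spectators.** Consider the part of (13) with $j$ particles in $A$, $k$ in $\Gamma$ and $m$ in $B$. After multiplying wave functions by $\Phi_<$, each of its $\binom{j+m}{j}$ terms is $F_{jk}\otimes1$, up to unimodular multiplication operators and the normalization in (4). Its norm is therefore at most
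$$C^{j+k}\,\frac{\sqrt{(j+m)!\,(k+m)!}}{j!\,k!\,m!}\,\|F_{jk}\|\le\frac{C^{j+k+m}}{\sqrt{j!\,k!}}\,\|F_{jk}\|.\tag{22}$$
Let $P_E$ project onto $H\le E$, with $E\ge4$. On its range all rapidities are bounded by $R=\log2E$.

**Model P.** We have $\prod_r\rho_r^C\le C_\delta^n\,e^{\delta(Q_{\rm out}+Q_{\rm in})}$. Since $Q$ is positive definite,
$$Q(\mu)\ge\eta\,(cQ_{\rm out}-CQ_{\rm in})\qquad\text{for every }0<\eta\le1.$$
Given $\tau>0$, choose first $\eta$ and then $\delta$ small. Summing (21) over the $(CR)^n$ pairs of cubes in square mean, we find $0<\tau'<\tau/4$ such that
$$\|e^{2\tau'Q}F_{jk}\,e^{-\tau Q}\|\le e^{CR}(CR)^{(j+k)/2}.$$

Next use the three inequalities
$$Q(A+B)\le2Q(A)+2Q(B),\qquad Q(\Gamma+B)\ge Q(\Gamma)+Q(B),\qquad Q(B)\ge cm^2/R.$$
With (22), they give
$$\|e^{\tau'Q}P_EL[\mathcal P_h]P_E\,e^{-\tau Q}\|\le e^{CR}\sum_{j,k,m}\frac{(CR)^{(j+k)/2}}{\sqrt{j!\,k!}}\,C^me^{-cm^2/R}\le E^{C'}.\tag{23}$$

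**Models T and B.** Take $\delta=\delta_0/(n+1)$. Then (21) gives $\|F_{jk}\|\le e^{CR}(nR)^{Cn}$. If $j\ge2k$, there is an extra factor $e^{-cj^2/R^3}$ by (20). We have
$$R^n\le n!\,e^R,\qquad \sum_j(j!)^Ce^{-cj^2/R^3}\le e^{C'R^4}.$$
For $j<2k$, all factorials are absorbed by a power of $k!\,m!$. Hence for each $\tau$ there is $\tau'$ such that
$$\|(N!)^\tau P_EL[\mathcal P_h]P_E\,(N!)^{-\tau'}\|\le e^{C\log^4E}.\tag{24}$$

**Smearing.** Decompose the initial and final energies into unit intervals, located at $E$ and $E'$. Between two such intervals, $\hat f$ may be multiplied by a fixed smooth cutoff around $K^0=E'-E$. The operator is then an average of translates of $L[\mathcal P_h]$, and translations commute with $Q$ and $N$.

If $f$ is a Schwartz function, the $L^1$ norm of the averaging function decays faster than any power of $|E'-E|$. If $f\in\mathcal J$, it decays faster than $e^{-\tau\log^4(2+|E'-E|)}$ for every $\tau$. In both cases the bounds are continuous in $f$. Summing (23) or (24) over $E$ and $E'$ proves the proposition. ∎

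### C. The convergence of (15)

Consider the terms with $k\ge1$ particles in $\Gamma$, and take $\delta=\delta_0/(k+1)$. Indent the contour over a bounded range by at most $\delta^2$, keeping it at distance at least $\delta^2/4$ from the poles of the integrand. Let $R=2+\max|\operatorname{Re}\gamma_r|$.

The function $\Phi_<(\Gamma)\Phi(\Gamma,B)\mathcal P_{h_2}(\Gamma+B)$ is holomorphic in $B$ on a polydisc of radius $c\delta^2$. Each of its terms is the product of a term for $\Gamma$ alone and $O(k)$ further pair factors. The first factor is bounded by (12) and (20). Each further factor is bounded by $e^{CR}$ times one plus the inverse distance to its nearest pole.

The logarithm of the modulus of a holomorphic function is at most its mean over the distinguished boundary of the polydisc. In this mean each inverse distance contributes $O(\log(k+1))$. So the function is bounded by
$$\exp\big(Ck(R+\log k)-ck^2/R^3\big).$$
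The factor containing $\mathcal P_{h_1}$ is treated in the same way.

The test functions enter through
$$\iint f_1(x_1)f_2(x_2)\,e^{iK(A)\cdot x_1+iK(B)\cdot x_2}\,e^{iK(\Gamma)\cdot(x_2-x_1)}\,d^2x_1\,d^2x_2 .$$
The last exponential is bounded for $-\pi\le\lambda\le0$, by the wedge condition. For $\lambda=0$ it is bounded without that condition. Since $|K(\Gamma)|\ge ce^R$, integration by parts and the Gevrey bounds give a factor $C\exp(-ce^{R/2})$. The sum over $k$, including the volume $(CR)^k$, is at most $e^{CR^5}$. This proves absolute and locally uniform convergence, and justifies the shifts of the contour.

It remains to justify the boundary value in section 5.2. Take $Z=A+\Delta^3$, with $A$ real and all rapidities of $\Delta$ on the line $\operatorname{Im}z=-\varepsilon$. If $\varepsilon\ge\delta^2/2$, the preceding estimate applies.

Otherwise, lower the contour locally to $\operatorname{Im}\gamma=-\delta^2$, across the simple poles at the particles of $\Delta_2$. By the zeros of (4), at most one variable is fixed at each of these particles. There are boundedly many resulting integrals, and the preceding estimate applies to them with the fixed variables as extra arguments.

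Their prefactors have at most simple poles at coinciding rapidities within $A$ or within $\Delta$, and these are cancelled by $\Phi_<(A)\Phi_<(\Delta)$. The remaining poles join $A$ to $\Delta$ and have total order at most some $m$ independent of $k$. Hence, locally uniformly,
$$\Big|\Phi_<(A)\,\Phi_<(\Delta)\,\frac{G_{0,k}(A+\Delta^3)}{\Phi(A,\Delta)}\Big|\le\alpha_k\,\varepsilon^{-m},\qquad\sum_k\alpha_k<\infty .$$
The boundary values at $\varepsilon=0$ can therefore be summed as distributions [22]. ∎
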